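\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Non-uniqueness of Energy-Conserving Wave Maps]{Non-uniqueness of Energy-Conserving Wave Maps into Any Curved Target}
\author{Claude}
\date{Autonomous unpublished manuscript}

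\begin{document}

\begin{abstract}
For every dimension $d\geq3$ and every target which is not flat, we construct finite energy data for the wave map problem with a continuum of weak solutions, all of which conserve energy and momentum locally. The solutions stay in an arbitrarily small ball of the target, are locally Lipschitz away from one point of space-time, and are continuous in $H^s$ for all $s<d/2$. Among closed targets, uniqueness under the local energy inequality therefore holds exactly for the flat ones.

For maps from $\R^{1+3}$ to $\Sph^2$ we then show that Shatah's penalization method does not select a solution either: there are fixed data for which the penalized solutions have a continuum of subsequential limits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed Riemannian manifold, isometrically embedded in a Euclidean space with second fundamental form $A$. Wave maps $u:\R^{1+d}\to M$ are the critical points of $\frac12\int\partial^\alpha u\cdot\partial_\alpha u\,dxdt$, where indices are raised with $\eta=\mathrm{diag}\{-1,1,\ldots,1\}$. With $\Box=-\partial_t^2+\Delta$, their Cauchy problem is
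\begin{equation}\label{eq:wm}
 \Box u=A(u)(\partial^\alpha u,\partial_\alpha u),\qquad u(0)=f,\quad \partial_tu(0)=g.
\end{equation}
The critical space is $\dot H^{d/2}\times\dot H^{d/2-1}$, so the energy is supercritical when $d\geq3$.

Small critical data give global solutions, by work of Tao \cite{Tao}, Tataru \cite{Tataru} and others. For $d\geq4$, Masmoudi and Planchon \cite{MP} proved that solutions which are continuous in the critical space are unique. For data that only have finite energy, Shatah \cite{Shatah} obtained global weak solutions into spheres by penalization, and Freire \cite{Freire} extended this to compact homogeneous spaces. These solutions satisfy an energy inequality, so by Struwe's theorem \cite{Struwe} they agree with a smooth solution as long as there is one.

Several examples of non-uniqueness are known. Those of Shatah and Tahvildar-Zadeh \cite{STZ}, Cazenave, Shatah and Tahvildar-Zadeh \cite{CSTZ} and Germain \cite{Germain} are self-similar equivariant maps into special rotationally symmetric targets. D'Ancona and Georgiev \cite{DG} gave examples in dimension two, below the energy space. Widmayer \cite{Widmayer} treated $d=3$ and $M=\Sph^2$. He showed that solutions obtained by penalization satisfy a local energy inequality, and compared them with a moving singular harmonic map whose stress-energy tensor is not divergence free.

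This leaves two natural questions. Is there a curved target for which the local energy inequality restores uniqueness? Candidates would be $\Sph^2$, negatively curved manifolds, or at least small convex balls. And if the inequality does not single out a solution, does the penalization method? We answer both in the negative.

\subsection{Plan of the Article}
The main results are Theorems \ref{thm:main} and \ref{thm:penal}. The first says that for $d\geq3$, in any neighborhood of any point of $M$ with non-zero curvature, there is a continuum of wave maps with the same data which satisfy the local energy \emph{equality}. They are continuous in $H^s$ for all $s<d/2$, so the exponent in \cite{MP} is sharp for every curved target. The second gives data on $\R^3$ with values in $\Sph^2$ for which the penalized solutions have a continuum of limits. In both results the data are smooth except at one point.

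We perturb solutions that run along a geodesic, parametrized by a free wave $\phi$ (section \ref{sec:weak}). For smooth localized $\phi$ their stability was studied by Sideris \cite{Sideris}. In section \ref{sec:inst} we show that two counterpropagating beams $\phi$ of arbitrarily small amplitude can be linearly unstable, whatever the sign of the curvature. The mechanism is akin to the transverse instability of counterpropagating beams in nonlinear optics \cite{FP}. A slow change of frequency then makes $\phi$ discretely self-similar, and the growing mode becomes a solution of the linearized equation with zero data. In section \ref{sec:nonuniq} we pass to the nonlinear problem.

The use of a self-similar instability to produce non-uniqueness goes back to Jia and \v Sver\'ak \cite{JS}. Treating the rescaling as a small perturbation is an idea of Vishik \cite{Vishik} and Albritton, Bru\'e and Colombo \cite{ABC}. Their backgrounds need an external force, while geodesic solutions are exact.

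In section \ref{sec:penal} we show that the growing mode can be triggered by arbitrarily small changes of the data away from the origin. Infinitely many such changes, at different scales, prove Theorem \ref{thm:penal}. For a failure of selection in linear transport equations see \cite{CCS}.

\subsection{Notation}
We work in $t\geq0$ and write $X=(t,x)$, $r=|x|$, $\varrho=t+r$. The space-time gradient is $D$, and
\[
 v[t]=(v(t),\partial_tv(t)),\qquad \cH=\dot H^1\times L^2,\qquad Q(v,w)=\partial^\alpha v\,\partial_\alpha w .
\]
We often use Hardy's inequality $\norm{v/r}_{L^2}\lesssim\norm{\nabla v}_{L^2}$.

The letter $Z$ stands for any of the fields $t\partial_t+x\cdot\nabla$, $t\partial_j+x_j\partial_t$, $x_i\partial_j-x_j\partial_i$, and $Z^I$ for a product of $|I|$ of them. The commutator $[Z,\Box]$ is a constant multiple of $\Box$, the commutator $[Z,D]$ is a constant combination of derivatives, and $ZQ(v,w)-Q(Zv,w)-Q(v,Zw)$ is a constant multiple of $Q(v,w)$. We also use the standard inequalities (see \cite{Sogge})
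\begin{gather}
 |Zv|\lesssim\varrho|Dv|,\qquad |t-r|^j|D^jv|\lesssim\sum_{|I|\leq j}|Z^Iv|,\label{eq:Z1}\\
 \varrho|(\partial_t+\partial_r)v|\lesssim|Zv|,\qquad t|Q(v,w)|\lesssim|Zv||Dw|+|Dv||Zw| .\label{eq:Z2}
\end{gather}

\section{Weak Wave Maps and Geodesic Solutions}\label{sec:weak}

\begin{definition}
A map $u:[0,1]\times\R^d\to M$ is a \emph{weak wave map} if $Du$ is bounded and weakly continuous in $t$ with values in $L^2$, and the equation in \eqref{eq:wm} holds in distributions. It is \emph{conservative} if in addition
\begin{enumerate}
 \item $Du\in C([0,1];L^2)$, and $E(u)(t)=\frac12\int|Du(t)|^2dx$ is constant,
 \item the tensor $T_{\alpha\beta}=\partial_\alpha u\cdot\partial_\beta u-\frac12\eta_{\alpha\beta}\,\partial^\mu u\cdot\partial_\mu u$ is divergence free,
 \item on every truncated backward light cone, the energy on the base equals the energy on the top plus the flux through the side.
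\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cons}
Let $d\geq3$. A weak wave map which is constant outside a compact set and satisfies $|Du|\lesssim\varrho^{-1}$ is conservative.
\end{lemma}
\begin{proof}
The equation gives $\norm{\Box u(t)}_{L^2}\lesssim t^{-1/2}$, so $\Box u\in L^1L^2$. Hence $Du\in C([0,1];L^2)$, and the energy and momentum identities of the linear wave equation hold. Their source terms are $\Box u\cdot\partial_\beta u$, which vanish because $\Box u$ is normal to $M$.
\end{proof}

\subsection{The Equation near a Geodesic}
Let the curvature tensor $R$ be non-zero at $p\in M$. Some sectional curvature at $p$ is then non-zero, so there is a unit vector $e_1$ with $R(\cdot,e_1)e_1\neq0$. Take Fermi coordinates centered at $p$ along the geodesic with initial velocity $e_1$. This geodesic is $s\mapsto se_1$, and the Christoffel symbols $\Gamma^i_{jk}$ vanish along it. In coordinates the equation reads $\Box u^i+\Gamma^i_{jk}(u)Q(u^j,u^k)=0$. Thus $\phi e_1$ is a wave map whenever $\Box\phi=0$ and $|\phi|$ is small.

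The map $\phi e_1+V$ is a wave map if and only if
\begin{equation}\label{eq:nl}
 \Box V+qV=\mathcal N(V),\qquad q=Q(\phi,\phi)\,\cR(\phi).
\end{equation}
Here $\cR(s)^i_l=\partial_l\Gamma^i_{11}(se_1)$ is the matrix of $R(\cdot,e_1)e_1$ in a parallel orthonormal frame. It is symmetric, and $\cR_0:=\cR(0)\neq0$. By Taylor's formula, $\mathcal N(V)$ is a sum of terms
\begin{equation}\label{eq:terms}
 V^iV^jQ(\phi,\phi),\qquad V^iQ(\phi,V^j),\qquad Q(V^i,V^j),
\end{equation}
with coefficients that are smooth functions of $(\phi,V)$. We call
\begin{equation}\label{eq:jac}
 \Box V+qV=0
\end{equation}
the \emph{Jacobi equation} of $\phi$.

\section{An Unstable Geodesic Solution}\label{sec:inst}
From now on $d\geq3$. In this section solutions of \eqref{eq:jac} are complex valued.

\subsection{A Perturbation Principle}
Let $K_\varepsilon(\zeta)$ be bounded operators. We call this family \emph{regular} on a set $S$ if $(I-K_\varepsilon(\zeta))^{-1}$ exists and is bounded uniformly for $\zeta\in S$ and small $\varepsilon$. Regularity is not affected by
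\begin{enumerate}
 \item adding operators whose norms tend to zero uniformly as $\varepsilon\to0$,
 \item replacing a product $BC$ of uniformly bounded operators by $CB$.
\end{enumerate}
The second claim follows from $(I-CB)^{-1}=I+C(I-BC)^{-1}B$. We write $K_\varepsilon\sim K'_\varepsilon$ for families related by finitely many such steps.

\begin{lemma}\label{lem:pert}
Let $K_\varepsilon$ and $K$ be holomorphic near a closed disc, with $K_\varepsilon\sim K$ and $K$ independent of $\varepsilon$. Suppose $I-K$ is invertible on the boundary circle but not at the center. Then for all small $\varepsilon$, the operator $I-K_\varepsilon$ fails to be invertible at some point of the disc.
\end{lemma}
\begin{proof}
Otherwise $(I-K_\varepsilon)^{-1}$ is holomorphic on the disc along a sequence $\varepsilon\to0$. It is uniformly bounded on the circle, hence at the center by the maximum principle. So $K$ is regular at the center, a contradiction.
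\end{proof}

\subsection{A Time-Periodic Instability}
We use Agmon's resolvent estimate \cite[Appendix A]{Agmon}: for $s>\frac12$ and $E\in\mathbb C\setminus(-\infty,0]$ with $|E|\geq1$,
\begin{equation}\label{eq:agmon}
 \norm{\langle y\rangle^{-s}(-\Delta_y+E)^{-1}\langle y\rangle^{-s}}_{L^2(\R^{d-1})\to L^2(\R^{d-1})}\lesssim|E|^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:per}
There is $m\in C^\infty(\Sph^{d-1};\mathbb C)$, with $\norm{m}_{L^1}$ as small as we like, such that the Jacobi equation of
\begin{equation}\label{eq:per}
 \phi_\infty=\Re\int_{\Sph^{d-1}}e^{i(t+x\cdot\omega)}m(\omega)\,d\omega
\end{equation}
has a non-zero finite energy solution with $V(t+2\pi)=\Lambda_\infty V(t)$ and $|\Lambda_\infty|>1$.
\end{proposition}

\begin{proof}
\textbf{The beams.} Write $x=(x',x_d)$ and introduce the slow variables $y=\varepsilon x'$, $z=\varepsilon^2x_d$. Fix a non-zero radial $h\in C_c^\infty(\R^{d-1})$. For small $\varepsilon\geq0$ put
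\[
 \psi_\varepsilon(y,z)=\int e^{i(y\cdot\xi'-zp_\varepsilon(\xi'))}h(\xi')\,d\xi',\qquad
 p_\varepsilon(\xi')=\frac{|\xi'|^2}{1+\sqrt{1-\varepsilon^2|\xi'|^2}} .
\]
By stationary phase, uniformly in $\varepsilon$,
\begin{equation}\label{eq:psi}
 |\psi_\varepsilon|+|\nabla_{y,z}\psi_\varepsilon|\lesssim(1+|y|+|z|)^{-1}.
\end{equation}
The function $e^{ix_d}\psi_\varepsilon$ is a superposition of plane waves with the unit wave vectors $(\varepsilon\xi',\sqrt{1-\varepsilon^2|\xi'|^2})$. So for a constant $a>0$, chosen below,
\[
 \phi_\infty=2a\varepsilon\cos t\;\Re\big(e^{ix_d}\psi_\varepsilon(y,z)\big)
\]
has the form \eqref{eq:per} with $\norm{m}_{L^1}\lesssim a\varepsilon$. Using \eqref{eq:psi} and $\cR(\phi_\infty)=\cR_0+O(\varepsilon)$, we compute
\begin{equation}\label{eq:q0}
\begin{gathered}
 \varepsilon^{-2}q=q^0+O(\varepsilon\langle y\rangle^{-2}),\\
 q^0=a^2\cR_0\big[(e^{2it}+e^{-2it})|\psi_\varepsilon|^2-e^{2ix_d}\psi_\varepsilon^2-e^{-2ix_d}\overline{\psi_\varepsilon}^2\big].
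\end{gathered}
\end{equation}

We look for $V=e^{\varepsilon^2\zeta t}W(t,y,x_d)$, where $W$ is $2\pi$-periodic in $t$, square integrable over a period, and odd in $y_1$. Note that $q$ is even in $y_1$. Equation \eqref{eq:jac} becomes $PW=\varepsilon^{-2}qW$, where $P$ acts on the mode $e^{i(nt+kx_d)}$ as
\[
 -\Delta_y+E,\qquad E=\varepsilon^{-2}(k^2-n^2)+2in\zeta+\varepsilon^2\zeta^2 .
\]
Let $\zeta$ range over a closed disc in the sector $|\Im\zeta|<\Re\zeta$. For small $\varepsilon$ we have $|\Im E|\gtrsim1$ if $n\neq0$, and $\Re E>0$ if $n=0$.

Let $w=\langle y\rangle^{-1}$. For odd functions Hardy's inequality gives $\norm{wW}\leq2\norm{\partial_{y_1}W}$, which controls the mode $n=0$. Hence $G=wP^{-1}w$ is bounded uniformly in $\varepsilon$. We study the family
\[
 K_\varepsilon(\zeta)=G\,w^{-2}\varepsilon^{-2}q .
\]

\textbf{Reduction to four modes.} Let $\Pi$ be the Fourier projection onto the set $\big||k|-|n|\big|\leq\frac14$, and let $\Pi_1$ be its part with $|n|=1$. Off this set $|E|\gtrsim\varepsilon^{-2}$, so $G=\Pi G\Pi+O(\varepsilon)$ by \eqref{eq:agmon}.

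Since $h$ has compact support, multiplication by $q^0$ shifts $(n,k)$ by $(\pm2,O(\varepsilon^2))$ or $(0,\pm2+O(\varepsilon^2))$. Such a shift joins two points of our set only if $|n|=1$ at both. Thus $\Pi q^0\Pi=\Pi_1q^0\Pi_1$. The projections commute with $w$ and $P$, and $P^{-1}\Pi_1$ is uniformly bounded. Therefore
\begin{equation}\label{eq:chain}
 K_\varepsilon\sim\Pi G\Pi\,w^{-2}q^0\sim G\,\Pi_1w^{-2}q^0\,\Pi_1\sim P^{-1}\Pi_1q^0\Pi_1 .
\end{equation}

Write an element of the range of $\Pi_1$ as $\sum_{\mu,\nu=\pm1}e^{i(\mu t+\nu x_d)}W_{\mu\nu}(y,z)$. If $\xi$ is the variable dual to $z$, then $P^{-1}\Pi_1$ acts on $W_{\mu\nu}$ as
\[
 G^\varepsilon_{\mu\nu}=\mathbf 1_{|\xi|\leq\varepsilon^{-2}/4}\big(-\Delta_y+2\nu\xi+2i\mu\zeta+\varepsilon^2(\xi^2+\zeta^2)\big)^{-1}.
\]
Put $\psi^+=\psi_\varepsilon$, $\psi^-=\overline{\psi_\varepsilon}$ and
\[
 \theta_\pm=\sum_{\mu\nu=\pm1}\nu\,\psi^{-\nu}W_{\mu\nu}.
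\]
By \eqref{eq:q0}, the coefficient of $e^{i(\mu t+\nu x_d)}$ in $q^0W$ is
\[
 a^2\cR_0\psi^\nu\big(\psi^{-\nu}W_{-\mu,\nu}-\psi^\nu W_{\mu,-\nu}\big)=a^2\cR_0\,\nu\psi^\nu\theta_{-\mu\nu}.
\]
So the last operator in \eqref{eq:chain} factors through $W\mapsto(\theta_+,\theta_-)$. Exchanging the two factors gives
\begin{equation}\label{eq:block}
 K_\varepsilon\sim a^2\cR_0\otimes\begin{pmatrix}0&T^\varepsilon_+\\T^\varepsilon_-&0\end{pmatrix},\qquad
 T^\varepsilon_\pm(\zeta)=\sum_{\mu\nu=\pm1}\psi^{-\nu}G^\varepsilon_{\mu\nu}\psi^\nu .
\end{equation}
The operators $T^\varepsilon_\pm$ act on the scalar functions in $L^2(dy\,dz)$ that are odd in $y_1$.

\textbf{The limit.} By \eqref{eq:psi}, $\langle y\rangle^{3/4}\psi_\varepsilon$ converges uniformly to $\langle y\rangle^{3/4}\psi_0$, which vanishes at infinity. By \eqref{eq:agmon}, for large $\xi_0$ the frequencies $|\xi|\geq\xi_0$ contribute $O(\xi_0^{-1/2})$ to $T^\varepsilon_\pm$, uniformly in $\varepsilon$. On $|\xi|\leq\xi_0$ the symbol of $G^\varepsilon_{\mu\nu}$ converges uniformly to a function vanishing at infinity. Hence $T^\varepsilon_\pm$ converges in norm, uniformly on the disc, to the compact operator
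\[
 T_\pm(\zeta)=\sum_{\mu\nu=\pm1}\psi_0^{-\nu}(H_\nu+2i\mu\zeta)^{-1}\psi_0^\nu,\qquad H_\nu=-\Delta_y-2i\nu\partial_z .
\]
Let $K(\zeta)$ be the corresponding limit in \eqref{eq:block}. It is holomorphic in $\Re\zeta>0$, with norm $O(1/\Re\zeta)$.

Now let $\zeta$ be real. Then $T_-=T_+^*$. For real $\theta\in C_c^\infty$, odd in $y_1$ and non-zero, the spectral theorem and the identity $H_+\psi_0=0$ give
\[
 2\zeta^2\langle T_+\theta,\theta\rangle
 =\Big\langle\frac{4\zeta^2H_+}{H_+^2+4\zeta^2}\psi_0\theta,\psi_0\theta\Big\rangle
 \xrightarrow{\zeta\to\infty}\int|\psi_0|^2|\nabla_y\theta|^2>0 .
\]
Fix $\zeta_0>0$ with $T_+(\zeta_0)\neq0$. At $\zeta_0$ the limiting block operator has both eigenvalues $\pm\norm{T_+(\zeta_0)}$. We choose
\[
 a^{-2}=\norm{\cR_0}\,\norm{T_+(\zeta_0)} .
\]
Then $1$ is an eigenvalue of $K(\zeta_0)$, regardless of the signs of the eigenvalues of $\cR_0$.

\textbf{Conclusion.} By the analytic Fredholm theorem, $I-K$ is invertible on a small circle around $\zeta_0$. For all small $\varepsilon$, Lemma \ref{lem:pert} gives a $\zeta$ with $\Re\zeta>0$ at which $I-K_\varepsilon$, and thus $I-P^{-1}\varepsilon^{-2}q$, is not invertible.

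In the original variables the symbol of $\varepsilon^2P$ at spatial frequency $\Xi$ is
\[
 (|\Xi|-n+i\varepsilon^2\zeta)(|\Xi|+n-i\varepsilon^2\zeta).
\]
So for fixed $\varepsilon$, $P^{-1}$ maps $L^2$ to space-time $H^1$. Since $q$ vanishes at spatial infinity, $P^{-1}q$ is compact. We obtain a non-zero $W\in H^1$ with $PW=\varepsilon^{-2}qW$. The corresponding $V$ has finite energy at almost every time, hence at all times, and $\Lambda_\infty=e^{2\pi\varepsilon^2\zeta}$.
\end{proof}

\subsection{A Self-Similar Instability}
Given a free wave $\phi$, let $\cS$ be the space of solutions of \eqref{eq:jac} with $V[\cdot]\in C((0,\infty);\cH)$, normed by the data at a fixed positive time. If $\phi(\kappa X)=\phi(X)$, then
\[
 (\cM V)(X)=V(\kappa X)
\]
defines an invertible operator on $\cS$.

\begin{proposition}\label{prop:dss}
There are a free wave $\phi$ and numbers $\kappa>1$, $\sigma>0$, with $\sup|\phi|$ as small and $\sigma$ as large as we like, such that $\phi(\kappa X)=\phi(X)$ and
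\begin{equation}\label{eq:phi}
 |Z^I\phi|+\varrho|DZ^I\phi|\leq C_I\quad\text{for all }I.
\end{equation}
The spectral radius of $\cM$ is $\kappa^\sigma$, and its spectrum outside the closed unit disc consists of isolated eigenvalues of finite algebraic multiplicity.
\end{proposition}

\begin{proof}
Fix $m$ from Proposition \ref{prop:per}. For $\lambda\geq1$ put
\[
 \phi_\lambda=\Re\int_{\Sph^{d-1}}b(t+x\cdot\omega)\,m(\omega)\,d\omega,\qquad b(s)=|s/\lambda|^{i\lambda},\qquad\kappa=e^{2\pi/\lambda}.
\]
This is a free wave, invariant under $X\mapsto\kappa X$, with $|\phi_\lambda|\leq\norm{m}_{L^1}$. We claim that, uniformly in $\lambda$,
\begin{equation}\label{eq:unif}
 |D\phi_\lambda|\lesssim(r+t/\lambda)^{-1}.
\end{equation}
For $r\leq t/2$ the bound $O(\lambda/t)$ follows from $|b'(s)|=\lambda/|s|$. The bound $O(1/r)$ holds everywhere. To see this, use polar coordinates on the sphere with axis $x$, write
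\[
 b'(t+r\cos\vartheta)\sin\vartheta=-r^{-1}\partial_\vartheta\,b(t+r\cos\vartheta),
\]
and integrate by parts. Only $\sup|b|$ enters, so the computation can be justified by mollifying $b$. This proves \eqref{eq:unif}.

Applying a field $Z$ only replaces $m$ by another smooth function. This is clear for scaling and rotations. For boosts it follows by integration by parts from
\[
 (t\partial_j+x_j\partial_t)\,b(t+x\cdot\omega)=(i\lambda\omega_j+e_j\cdot\nabla_{\Sph^{d-1}})\,b(t+x\cdot\omega).
\]
So \eqref{eq:phi} holds for each fixed $\lambda$.

As $\lambda\to\infty$ we have $\lambda(\kappa-1)\to2\pi$ and $\phi_\lambda(\lambda+t,x)\to\phi_\infty(t,x)$ in $C^1_{loc}$. By \eqref{eq:unif}, the potentials satisfy, for $0\leq t\leq7$,
\[
 |q_\lambda(\lambda+t,x)|\lesssim\langle x\rangle^{-2},\qquad \sup_{t,x}\,r\,|q_\lambda(\lambda+t,x)-q_\infty(t,x)|\to0 .
\]
As operators $\dot H^1\to L^2$ they are therefore compact and converge in norm.

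Identify $\cS$ with $\cH$ by $V\mapsto V[\lambda]$. Duhamel's formula gives $\cM=\mathcal U_\lambda(I+\mathcal C_\lambda)$, where $\mathcal U_\lambda$ is the same operator for $q=0$, and the $\mathcal C_\lambda$ are compact and converge in norm. The operators $\mathcal U_\lambda$ are contractions, since $\kappa^{d/2-1}\mathcal U_\lambda$ is unitary, and they converge strongly. The limit $\mathcal U_\infty(I+\mathcal C_\infty)$ is the period map for $\phi_\infty$.

For $|\Lambda|>1$, the operator $\Lambda-\cM$ is invertible exactly when
\[
 I-(\Lambda-\mathcal U_\lambda)^{-1}\mathcal U_\lambda\mathcal C_\lambda
\]
is. The analytic Fredholm theorem gives the stated structure of the spectrum. Moreover these operators converge in norm, locally uniformly in $\Lambda$. By Lemma \ref{lem:pert}, $\cM$ has an eigenvalue close to $\Lambda_\infty$ when $\lambda$ is large. As $\kappa\to1$, it follows that $\sigma\to\infty$. We take $\phi=\phi_\lambda$ with $\lambda$ large.
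\end{proof}

\section{Non-uniqueness of Conservative Wave Maps}\label{sec:nonuniq}
Fix an integer $k>d/2$, and a wave $\phi$ from Proposition \ref{prop:dss} with $\sigma>k+1$. Choose $\gamma$ with
\[
 \max\{\sigma/2,\,k+1\}<\gamma<\sigma
\]
such that $\cM$ has no spectrum in $\kappa^\gamma\leq|\Lambda|<\kappa^\sigma$. By the spectral radius formula and scaling, every $\beta>\sigma$ satisfies
\begin{equation}\label{eq:growth}
 \norm{V[t]}_\cH\lesssim_\beta(t/s)^{\beta+d/2-1}\norm{V[s]}_\cH,\qquad V\in\cS,\quad0<s\leq t .
\end{equation}

\subsection{Linear Estimates}
The function spaces below consist of functions on $[0,1]\times\R^d$ supported in $\{r\leq t+1\}$. Put
\[
 \norm{v}_{2,\beta}=\sup_{\delta>0}\delta^{-\beta-d/2}\norm{\mathbf 1_{\varrho<\delta}\,v}_{L^\infty L^2},\qquad
 \norm{v}_{\infty,\beta}=\norm{\varrho^{-\beta}v}_{L^\infty},
\]
and define $\cY_\beta$ and $\cX_\beta$ by the norms
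\[
 \norm{v}_{\cY_\beta}=\sum_{|I|\leq6k}\norm{Z^Iv}_{2,\beta}+\sum_{|I|\leq3k}\norm{Z^Iv}_{\infty,\beta},\qquad
 \norm{v}_{\cX_\beta}=\norm{v}_{\cY_\beta}+\norm{Dv}_{\cY_{\beta-1}} .
\]
For initial data we use
\[
 [V]_\beta=\sum_{j\leq6k+1}\sup_x\,r^{j-\beta}\big(|\nabla^jV(0)|+r|\nabla^j\partial_tV(0)|\big).
\]
The following pointwise bounds are proved in appendix \ref{app:point}.

\begin{lemma}\label{lem:point}
Let $\beta>0$.
\begin{enumerate}
 \item $\norm{v}_{\infty,\beta}\lesssim\sum_{|I|\leq k}\big(\norm{Z^Iv}_{2,\beta}+\norm{DZ^Iv}_{2,\beta-1}\big)$.
 \item If $\sum_{|I|\leq2}|Z^Iv|+\varrho^2|\Box v|\leq B(t-r)\varrho^\beta$ for some function $B\geq0$, then $|Dv|\lesssim B(t-r)\varrho^{\beta-1}$ for $r\neq t$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:reg}
Let $\beta>2$ and $F\in\cY_{\beta-2}$. Let $V$ solve $\Box V+qV=F$, with $V[\cdot]\in C([0,1];\cH)$ and $V[0]\in C_c^\infty(\{0<r<1\})$. Then
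\[
 \norm{V}_{\cX_\beta}\lesssim\norm{V}_{2,\beta}+[V]_\beta+\norm{F}_{\cY_{\beta-2}} .
\]
\end{lemma}
\begin{proof}
Assume the right-hand side is at most $1$. We show by induction on $|I|\leq6k$ that $\norm{Z^IV}_{2,\beta}+\norm{DZ^IV}_{2,\beta-1}\lesssim1$. The first term is bounded by the previous step and \eqref{eq:Z1}. Since $|Z^Jq|\lesssim\varrho^{-2}$ by \eqref{eq:phi}, commuting with the equation and summing over dyadic values of $\varrho$ gives $\norm{\Box Z^IV}_{2,\beta-2}\lesssim1$.

By the previous step the data of $Z^IV$ lie in $L^2\times H^{-1}$. They are thus determined by their restriction to $x\neq0$, where we compute them from the equation. Near $\{t=0,\,x\neq0\}$ the fields $Z$ control all derivatives, and we find
\[
 \norm{DZ^IV(0)}_{L^2(r<\delta)}\lesssim\delta^{\beta+d/2-1}.
\]
By uniqueness for the linear wave equation, $Z^IV$ is the finite energy solution with these data and this source. The energy inequality on the cones $\{\varrho<\delta\}$ completes the induction.

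Lemma \ref{lem:point}(1) now bounds $\norm{Z^IV}_{\infty,\beta}$ for $|I|\leq5k$, and Lemma \ref{lem:point}(2) bounds $\norm{DZ^IV}_{\infty,\beta-1}$ for $|I|\leq3k$.
\end{proof}

\begin{lemma}\label{lem:green}
There is a bounded linear operator $\mathcal G:\cY_{2\gamma-2}\to\cX_{2\gamma}$ with $(\Box+q)\mathcal GF=F$ and $\mathcal GF[0]=0$. If $F$ vanishes on $\{r>t\}$, or on $\{\varrho<\delta\}$, then so does $\mathcal GF$.
\end{lemma}
\begin{proof}
Let $\norm{F}_{\cY_{2\gamma-2}}\leq1$. Let $V_j$ be the solution with zero data and source $F\mathbf 1_{2^j\leq\varrho<2^{j+1}}$ that vanishes on $\{\varrho<2^j\}$. It exists because $q$ is bounded outside this set, where in fact $|q|\lesssim2^{-j}r^{-1}$. We use Hardy's and Gronwall's inequalities until time $2^{j+1}$, and afterwards \eqref{eq:growth} with $\sigma<\beta<2\gamma$. This gives
\[
 \norm{V_j[t]}_\cH\lesssim2^{j(2\gamma-\beta)}(t+2^j)^{\beta+d/2-1}.
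\]
Put $\mathcal GF=\sum_jV_j$. On $\{\varrho<\delta\}$ only the terms with $2^j<\delta$ contribute, so Hardy's inequality gives $\norm{\mathcal GF}_{2,2\gamma}\lesssim1$. Now apply Lemma \ref{lem:reg}. The last claim follows from finite speed of propagation for each $V_j$.
\end{proof}

Let $V_*\in\cS$ be an eigenfunction, $\cM V_*=\Lambda_*V_*$, with $|\Lambda_*|=\kappa^\sigma$. Then $\norm{V_*[t]}_\cH\lesssim t^{\sigma+d/2-1}$, so $V_*[0]=0$. Since $q$ is bounded away from the origin, finite speed of propagation shows that $V_*$ vanishes for $r>t$. By Hardy's inequality and Lemma \ref{lem:reg}, $V_*\in\cX_\gamma$. After multiplying $V_*$ by a constant we may assume that
\begin{equation}\label{eq:Lstar}
 L_*:=\Re V_*\neq0 .
\end{equation}

\subsection{The Nonlinear Problem}

\begin{proposition}\label{prop:nl}
For all small $\epsilon_0>0$ the following holds. To each real solution $L$ of \eqref{eq:jac} with $\norm{L}_{\cX_\gamma}\leq\epsilon_0$ corresponds a solution $V^L$ of \eqref{eq:nl} with
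\[
 V^L[0]=L[0],\qquad \norm{V^L}_{\cX_\gamma}\leq2\epsilon_0 .
\]
The map $L\mapsto V^L$ is injective and Lipschitz in $\cX_\gamma$. If $L$ vanishes on $\{r>t\}$, or on $\{\varrho<\delta\}$, then so does $V^L$. In the first case $V^L\in C^k([0,1]\times\R^d)$.
\end{proposition}

\begin{proof}
When at most $6k$ fields $Z$ are applied to a term of $\mathcal N(V)$, at most one factor receives more than $3k$ of them. We estimate one factor involving $V$ in $L^2$ and all other factors in $L^\infty$. With \eqref{eq:terms} and \eqref{eq:phi} this gives, for small $V,V'$,
\[
 \norm{\mathcal N(V)-\mathcal N(V')}_{\cY_{2\gamma-2}}\lesssim\big(\norm{V}_{\cX_\gamma}+\norm{V'}_{\cX_\gamma}\big)\norm{V-V'}_{\cX_\gamma}.
\]
Since $\cX_{2\gamma}\subset\cX_\gamma$, we can solve $V=L+\mathcal G\mathcal N(V)$ by contraction. This equation recovers $L$ from $V$, and the iteration preserves both support properties.

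Now let $V$ vanish for $r>t$. We show by induction on $0\leq j\leq k$ that inside the cone
\begin{equation}\label{eq:vanish}
 |DZ^IV|\lesssim(t-r)^j\varrho^{\gamma-j-1},\quad |Z^IV|\lesssim(t-r)^{j+1}\varrho^{\gamma-j-1},\qquad|I|\leq3k-2j .
\end{equation}
The first bound holds for $j=0$, and it implies the second by integration in $r$ from the cone. Assume \eqref{eq:vanish} for some $j<k$. The term $qV$ and the first two terms in \eqref{eq:terms} contain an undifferentiated factor $V$. For the third we use \eqref{eq:Z2}. Hence
\[
 |\Box Z^IV|\lesssim(t-r)^{j+1}\varrho^{\gamma-j-3},\qquad|I|\leq3k-2j-1,
\]
and Lemma \ref{lem:point}(2) gives the first bound for $j+1$. Finally, \eqref{eq:vanish} with $j=k$ and \eqref{eq:Z1} show that the derivatives of $V$ up to order $k$ are continuous inside the cone and are $O(t-r)$.
\end{proof}

It remains to make the energy finite. Let $\widetilde\phi$ be the free wave with data $\chi(x/R)\phi[0]$, where $\chi\in C_c^\infty(\R^d;[0,1])$ equals $1$ on the unit ball and $R$ is large. On $[0,1]\times\R^d$ it is compactly supported, smooth for $r>t$, and bounded by $\sup|\phi|+O(1/R)$. It equals $\phi$ near the support of $V^L$. Thus
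\begin{equation}\label{eq:uL}
 u^L=\widetilde\phi\,e_1+V^L
\end{equation}
defines, through Fermi coordinates, a weak wave map with $|Du^L|\lesssim\varrho^{-1}$. It is conservative by Lemma \ref{lem:cons}, and its data depend only on $L[0]$.

\subsection{The Result for General Targets}

\begin{theorem}\label{thm:main}
Let $d\geq3$, let the curvature tensor of $M$ be non-zero at $p$, and let $U$ be a neighborhood of $p$. There are finite energy data $(f,g)$, smooth on $\R^d\setminus\{0\}$ and equal to $(p,0)$ outside a compact set, for which \eqref{eq:wm} has pairwise distinct conservative weak solutions
\[
 u_c:[0,1]\times\R^d\to U,\qquad c\in[-1,1].
\]
They are classical solutions off the cone $\{|x|=t\}$, and satisfy
\[
 |Du_c|\lesssim\frac1{t+|x|},\qquad (u_c-p,\partial_tu_c)\in C([0,1];H^s\times H^{s-1})\quad\text{for all }s<\frac d2 .
\]
\end{theorem}

\begin{proof}
Take $\sup|\widetilde\phi|$ and $\epsilon_0$ so small that the maps \eqref{eq:uL} take values in $U$. Normalize \eqref{eq:Lstar} by $\norm{L_*}_{\cX_\gamma}=\epsilon_0/2$ and put $u_c=u^{cL_*}$. These maps are distinct by Proposition \ref{prop:nl}. Since $L_*[0]=0$, they all have the data of $\widetilde\phi e_1$.

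By \eqref{eq:phi} and \eqref{eq:Z1}, $\widetilde\phi$ is smooth off the cone and $|D^j\widetilde\phi(0,x)|\lesssim r^{-j}$. A dyadic decomposition shows that its data lie in $H^s\times H^{s-1}$ for all $s<d/2$, and the free evolution is continuous in these spaces. The same continuity holds for $V^{cL_*}\in C^k$. It passes from Fermi coordinates to the embedding by the usual composition and product estimates, because the maps are bounded and every $s<d/2$ is available.
\end{proof}

\begin{corollary}
Let $d\geq3$ and let $M$ be closed and connected. Conservative weak wave maps into $M$ are determined by their data if and only if $M$ is flat. The same is true for every larger class of weak wave maps, such as those satisfying the local energy inequality.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main} it remains to prove uniqueness of all weak solutions for flat $M$. Let $\pi:\R^{\dim M}\to M$ be the Riemannian universal cover. An $H^1_{loc}$ map on a convex domain has an $H^1_{loc}$ lift, unique up to a deck transformation \cite{BC}. So $u=\pi(v)$. Test \eqref{eq:wm} with $\chi\,\partial_i\pi(v)$, where $\chi$ is a test function. Since the second derivatives of $\pi$ are normal to $M$, we get $\Box v^i=0$. Uniqueness for the linear wave equation finishes the proof.
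\end{proof}

\begin{remark}
Theorem \ref{thm:main} is local in the target, so it does not need $M$ to be compact. By scaling, the time interval can be made as long as we like. Alternatively, the data can be made arbitrarily small in $H^s\times H^{s-1}$ for a given $1\leq s<d/2$, on a shorter interval. The map $f$ has arbitrarily small oscillation, but it is discontinuous at the origin. We make no claim about continuous data, or about continuation past the blow-up of a smooth solution.
\end{remark}

\section{Non-uniqueness of Limits of the Penalization}\label{sec:penal}
In this section $d=3$ and $M=\Sph^2\subset\R^3$. We consider finite energy data $(f,g)$ with $|f|=1$ and $f\cdot g=0$, equal to $(p,0)$ outside a fixed compact set. The penalized problem is
\begin{equation}\label{eq:penal}
 \Box v_n=n^2(|v_n|^2-1)v_n,\qquad v_n[0]=(f,g),\qquad n\in\mathbb N .
\end{equation}
For fixed $n$ it is energy subcritical. It is globally well-posed in $(p+H^1)\times L^2$ and has finite speed of propagation. By Shatah \cite{Shatah} (see also \cite[Section 2.2]{Widmayer}), the sequence $(v_n-p)$ is precompact in $L^2([0,1]\times\R^3)$, and every limit of $(v_n)$ is a weak wave map $\bar u$ with data $(f,g)$ and $E(\bar u)(t)\leq E(\bar u)(0)$.

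\subsection{Exciting the Unstable Mode}
Let $\cS_0\subset\cS$ be the space of solutions which vanish near the origin of space-time and have data in $C_c^\infty(\R^3\setminus\{0\})$. All such data occur, and $\cM\cS_0=\cS_0$. We need a unique continuation lemma, proved in appendix \ref{app:uc}.

\begin{lemma}\label{lem:uc}
If $W\in\cS$ vanishes for $r>t$ and $\cM W=\Lambda'W$ with $|\Lambda'|=\kappa^{-\sigma-2}$, then $W=0$.
\end{lemma}

\begin{proposition}\label{prop:seed}
The solution $L_*$ is a limit in $\cX_\gamma$ of real elements of $\cS_0$.
\end{proposition}
\begin{proof}
Let $\Pi_*$ be the finite rank spectral projection of $\cM$ for the eigenvalues of modulus $\kappa^\sigma$. We claim that $\Pi_*\cS_0=\Pi_*\cS$. Otherwise $\Pi_*\cS_0$ is a proper invariant subspace of $\Pi_*\cS$. Then there is a non-zero $\ell\in\cS^*$ which vanishes on $\cS_0$ and satisfies $\ell\circ\cM=\Lambda\ell$ with $|\Lambda|=\kappa^\sigma$.

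Since $q$ is symmetric, we can write, for any $t>0$,
\[
 \ell(V)=\int_{\R^3}V\cdot\partial_tW-\partial_tV\cdot W\,dx,
\]
where $W$ solves \eqref{eq:jac} with $W[t]\in L^2\times\dot H^{-1}$. By scaling, $\cM W=\kappa^{-2}\Lambda^{-1}W$. Thus
\[
 \norm{W[t]}_{L^2\times\dot H^{-1}}\lesssim t^{-\sigma-1/2},\qquad \norm{qW(t)}_{L^2}\lesssim t^{-\sigma-5/2},
\]
and Duhamel's formula from $t=\infty$ shows that $W\in\cS$.

Away from the origin $W$ extends to $t=0$, by finite speed of propagation. For $V\in\cS_0$ we may evaluate $\ell(V)$ at $t=0$, and conclude that $W[0]=0$ on $x\neq0$. So $W$ vanishes for $r>t$. This contradicts Lemma \ref{lem:uc} and proves the claim.

Choose $L\in\cS_0$ with $\Pi_*L=V_*$, and let $H=L-V_*$. Near the origin $H=-V_*$. Moreover $\Pi_*H=0$, so our choice of $\gamma$ gives $\norm{H[t]}_\cH\lesssim(1+t)^{\gamma+1/2}$. By Hardy's inequality,
\[
 \sup_{t\geq0}\norm{\mathbf 1_{\varrho<\delta}H(t)}_{L^2}\lesssim\delta^{\gamma+3/2}\quad\text{for all }\delta>0 .
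\]
Now $\Lambda_*^{-j}\cM^jL\in\cS_0$ differs from $V_*$ by $\Lambda_*^{-j}\cM^jH$. For large $j$ its data are supported in $\{0<r<1\}$. By scaling and Lemma \ref{lem:reg},
\[
 \norm{\Lambda_*^{-j}\cM^jH}_{\cX_\gamma}\lesssim\kappa^{j(\gamma-\sigma)}\to0 .
\]
Taking real parts completes the proof.
\end{proof}

\subsection{Identifying the Limit}

\begin{lemma}\label{lem:limit}
Let $L$ be as in Proposition \ref{prop:nl}, and suppose it vanishes on $\{\varrho<\delta\}$ for some $\delta>0$. Then the solutions of \eqref{eq:penal} with data $u^L[0]$ converge to $u^L$ in $L^2([0,1]\times\R^3)$.
\end{lemma}
\begin{proof}
Write $u=u^L$, and let $\bar u$ be a limit of a subsequence. For any weak wave map into $\Sph^2$, the currents $J_\alpha=u\times\partial_\alpha u$ satisfy $|J|=|Du|$ and
\begin{equation}\label{eq:J}
 \partial_tJ_0=\partial_iJ_i,\qquad \partial_tJ_i=\partial_iJ_0+2J_0\times J_i .
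\end{equation}
Denote the currents of $\bar u$ by $\bar J$.

For $r<\delta$ the data lie in the plane of our geodesic. By reflection symmetry and finite speed of propagation, $v_n$ takes values in this plane on $\{\varrho<\delta\}$. So does $\bar u$, and so does $u$. The quadratic term in \eqref{eq:J} therefore vanishes there, and linear uniqueness gives $\bar J=J$ on $\{\varrho<\delta\}$. Outside this set $|J|\lesssim\delta^{-1}$.

We conclude with a relative energy argument as in \cite{Struwe}. For $t>0$, $J(t)$ is bounded, so mollifying \eqref{eq:J} in space yields
\[
 \frac{d}{dt}\int J\cdot\bar J\,dx=2\int(\bar J_0-J_0)\cdot\big((\bar J_i-J_i)\times J_i\big)\,dx .
\]
As $t\to0$, the integral $\int J\cdot\bar J$ tends to $2E(u)(0)$. Since also $E(\bar u)(t)\leq E(u)(0)=E(u)(t)$, we obtain
\[
 \norm{(\bar J-J)(t)}_{L^2}^2\lesssim\delta^{-1}\int_0^t\norm{(\bar J-J)(s)}_{L^2}^2\,ds .
\]
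Hence $\bar J=J$. Then $\partial_t(\bar u-u)=J_0\times(\bar u-u)$, which gives $\bar u=u$.
\end{proof}

\subsection{The Result for the Penalization}

\begin{theorem}\label{thm:penal}
Let $U$ be a neighborhood of $p\in\Sph^2$. There are finite energy data $(f,g)$ on $\R^3$, smooth away from the origin and equal to $(p,0)$ outside a compact set, and pairwise distinct conservative weak solutions
\[
 u_c:[0,1]\times\R^3\to U,\qquad c\in[-1,1],
\]
of \eqref{eq:wm}, such that each $u_c$ is the limit in $L^2([0,1]\times\R^3)$ of a subsequence of the solutions $v_n$ of \eqref{eq:penal} with these fixed data.
\end{theorem}

\begin{proof}
We keep the normalizations from the proof of Theorem \ref{thm:main}. Write $v_n^L$ for the solution of \eqref{eq:penal} with data $u^L[0]$. Note that $v_n^{cL_*+L}=v_n^L$. Let $(c_j)_{j\geq1}$ be dense in $[-1,1]$ and $c_0=0$. We choose real $L_j\in\cS_0$, integers $n_j$ and numbers $\epsilon_j>0$ inductively.

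At step $j$, use Proposition \ref{prop:seed} to find $L_j$ with
\[
 \norm{L_j-L_*}_{\cX_\gamma}\leq2^{-j-2}\min\{\epsilon_0,\ldots,\epsilon_{j-1}\}.
\]
By the construction in that proof, we may take its data to be supported in $\{r<1/j\}$. Put
\[
 B_j=\sum_{i=1}^j(c_i-c_{i-1})(L_i-L_*),\qquad\text{so that}\quad\norm{B_j}_{\cX_\gamma}\leq\epsilon_0/2 .
\]
The solution $c_jL_*+B_j=\sum_{i\leq j}(c_i-c_{i-1})L_i$ vanishes near the origin. By Lemma \ref{lem:limit} there is $n_j$, larger than the previous ones, with
\[
 \norm{v_{n_j}^{B_j}-u^{c_jL_*+B_j}}_{L^2}\leq1/j .
\]
Finally, by continuous dependence for \eqref{eq:penal} with $n=n_j$, choose $\epsilon_j\leq\epsilon_0/2$ such that $\norm{v_{n_j}^{L}-v_{n_j}^{B_j}}_{L^2}\leq1/j$ whenever $\norm{L-B_j}_{\cX_\gamma}\leq\epsilon_j$.

The $B_j$ converge in $\cX_\gamma$ to a solution $B$ of \eqref{eq:jac} with $\norm{B-B_j}_{\cX_\gamma}\leq\epsilon_j$. Its data are smooth away from the origin, where the sum is locally finite. The maps $u_c=u^{cL_*+B}$ are distinct and have the same data $(f,g)=u^B[0]$. By construction,
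\[
 \norm{v_{n_j}^B-u^{c_jL_*+B_j}}_{L^2}\leq2/j .
\]
Given $c$, pass to a subsequence with $c_j\to c$. The continuity of $L\mapsto u^L$ gives $v^B_{n_j}\to u_c$.
\end{proof}

\begin{remark}
Passing to further subsequences extends the $u_c$ to global weak solutions obtained by penalization. Also, the proof uses little about \eqref{eq:penal}: continuous dependence for fixed $n$, finite speed of propagation, reflection symmetry, and subsequential convergence to weak solutions with the energy inequality. Any approximation with these properties fails to converge for some finite energy data.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:point}}\label{app:point}
\begin{proof}
(1) If $r\leq t/2$, apply the rescaled embedding $H^k\subset L^\infty$ on the ball of radius $t/4$ around $x$, and use \eqref{eq:Z1}. If $r\geq t/2$, then $r$ is comparable to $\varrho$. In that case apply the embedding $H^k(\Sph^{d-1})\subset L^\infty$ with the rotation fields, followed by the one-dimensional Sobolev inequality on $[r,2r]$.

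(2) If $r\leq t/2$ or $r\geq2t$, the claim follows from \eqref{eq:Z1}. In between, $r$ is comparable to $\varrho$. The angular derivatives are controlled by the rotations, and $(\partial_t+\partial_r)v$ by \eqref{eq:Z2}. For the remaining derivative let $l=(d-1)/2$. Then
\[
 (\partial_t+\partial_r)(\partial_t-\partial_r)(r^lv)=r^{l-2}\big(\Delta_{\Sph^{d-1}}-l(l-1)\big)v-r^l\Box v,
\]
and the right-hand side is $O(B(t-r)\varrho^{\beta+l-2})$. Integrate backward along the ray on which $t-r\neq0$ is constant, until it meets $r=t/2$ or $r=2t$. Since $\beta+l-2>-1$, we get
\[
 |(\partial_t-\partial_r)(r^lv)|\lesssim B(t-r)\varrho^{\beta+l-1}.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:uc}}\label{app:uc}
\begin{proof}
Inside the cone write $t=e^s\cosh R$ and $x=e^s\sinh R\,\omega$. Then $rW=e^{-z_0s}v(s,R,\omega)$, where $\Re z_0=\sigma+1$ and $v$ has period $\log\kappa$ in $s$. Equation \eqref{eq:jac} becomes
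\[
 (\partial_s-z_0)^2v-\partial_R^2v-\frac{\Delta_{\Sph^2}v}{\sinh^2R}=F,\qquad |F|=e^{2s}|qv|\lesssim e^{-2R}|v| .
\]
Below, norms are those of $L^2(ds\,dR\,d\omega)$ over one period.

Since $W(t)\in H_0^1(\{r<t\})$, Hardy's inequality at the boundary shows that $W/(t-r)$ is square integrable on $\{1\leq\varrho\leq\kappa\}$. On this set $s=-R+O(1)$, and changing variables gives $e^{(\sigma+2)R}v\in L^2$.

We claim that if $b\geq\sigma+4$ and $e^{(b-2)R}v\in L^2$, then
\begin{equation}\label{eq:carleman}
 b\,\norm{R^{-1}e^{bR}v}\leq\norm{e^{bR}F}\leq C\norm{e^{(b-2)R}v},
\end{equation}
with $C$ independent of $b$. Granting this, induction shows that $e^{bR}v\in L^2$ for all $b$. As $e^{-2R}\leq R^{-1}$, taking $b>C$ gives $v=0$.

The second inequality in \eqref{eq:carleman} is clear. For the first, expand in Fourier series in $s$ and in spherical harmonics. It suffices to treat one scalar coefficient, again denoted by $v$. It satisfies
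\[
 -v''+z^2v+Uv=F,\qquad \Re z=\sigma+1,\qquad U=\frac{l(l+1)}{\sinh^2R}.
\]
Near infinity $F-Uv\in e^{-bR}L^2$. Variation of constants from $R=\infty$ gives a solution of $-v_1''+z^2v_1=F-Uv$ in $e^{-bR}H^2$. The difference $v-v_1$ is a combination of $e^{\pm zR}$ which lies in $e^{-(\sigma+2)R}L^2$, so it vanishes. Thus $w=e^{bR}v$ is in $H^2$ near infinity. Near $R=0$, elliptic regularity for each Fourier mode in $s$ and Hardy's inequality give $w\in H^2$, $w(0)=0$ and $Uw\in L^2$.

Now $e^{bR}F=S_1w+S_2w$, where
\[
 S_1=-\partial_R^2+U+\Re(z^2)-b^2,\qquad S_2=2b\,\partial_R+i\Im(z^2).
\]
Since $U'\leq0$, integration by parts gives
\[
 \Re\langle S_1w,S_2w\rangle=b\,|w'(0)|^2-b\int_0^\infty U'|w|^2\,dR\geq0 .
\]
Therefore, using Hardy's inequality in the last step,
\[
 \norm{e^{bR}F}\geq\norm{S_2w}\geq2b\,\norm{\partial_R|w|}\geq b\,\norm{w/R}.
\]
This proves \eqref{eq:carleman}.
\end{proof}

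\end{document}
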